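\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{rk}{\begin{quote}\footnotesize{\bf Remark} --}{\end{quote}}
\newenvironment{preuve}{\medbreak\noindent{\bf Proof~---}}{\hfill$\square$\medbreak}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title{From the threefold $X\times X\times X$ to the number of points\\ of curves over non-square finite fields}
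\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every curve of genus $g$ over a prime field $\FF_p$ has at most $\sqrt{8/3}\,g\sqrt p+5p^{4/3}$ rational points. This lowers the bounds of Weil, Serre, Ihara and Oesterl\'e by a constant factor when $g$ is large compared to $p^{5/6}$ and $g/p$ stays away from $3/2$ from below. A similar bound holds over every non-square field, so that in large characteristic no curve over such a field comes close to the Hermitian curve. The proof computes an Euler characteristic on $X\times X\times X$. It uses the fact that a correspondence having high contact with the diagonal at a generic point is nearly closed under composition, which forces its number of branches to be close to a power of the characteristic.
\end{abstract}

\section*{Introduction}

Throughout, $X$ is a smooth projective curve of genus $g$, absolutely irreducible over a field $\FF_q$ of characteristic $p$, and $N=\sharp X(\FF_q)$. Weil's inequality $N\le q+1+2g\sqrt q$ expresses the Hodge index Theorem on $X\times X$ for the diagonal and the graph of the Frobenius morphism. Hallouin and Perret \cite{HP14,HP19} bring in the graphs of its iterates, and obtain a hierarchy of bounds which agree with those that Oesterl\'e drew from the explicit formulae \cite{Serre}. Up to the genus $g_2=\sqrt q(\sqrt q-1)/2$, the best of them is Weil's. From $g_2$ to $g_3=\sqrt q(q-1)/\sqrt2$, it is Ihara's bound \cite{Ihara}, which reads, up to terms of lower order,
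\begin{equation}\label{Ihara}
N\le q+1+\sqrt{2qg^2+q^2g}.
\end{equation}
The last question of \cite{HP14} is whether further geometric or arithmetic constraints lower these bounds.

If $q$ is a square, the Hermitian curve attains Weil's bound in genus $g_2$. If it is not, the refinements known to hold for all curves, such as those of Serre \cite{Serre} and of Howe and Lauter \cite{HL}, gain $O(g)$ points, which is negligible against $g\sqrt q$. Larger gains over prime fields go back to Stark \cite{Stark} and to St\"ohr and Voloch \cite{SV}, but they require a special model of the curve, for instance a hyperelliptic or a plane one. To our knowledge, it was not excluded that $N\sim 2g\sqrt p$ for curves of genus about $p/2$ over $\FF_p$.

\medskip

We show that this cannot happen. Our main result, Theorem~\ref{main}, states that for every non-square $q$ and every curve $X$ over $\FF_q$,
\[
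\boxed{\;N\le \sqrt{8/3}\;g\sqrt q+5\,\frac{q^{3/2}}{p^{1/6}}\;}
\qquad\qquad(\sqrt{8/3}=1.632\ldots).
\]
For $q=p$ the second term is $5p^{4/3}$, and it is negligible as soon as $g/p^{5/6}$ is large. The table compares the resulting limits for $N/(g\sqrt p)$ as $p\to\infty$.
\[
\begin{array}{|l|cccc|}\hline
\text{genus}& p^{0.9}& p/2& p& 3p/2\\ \hline
\text{Weil--Oesterl\'e}&2&2&1.732\ldots&1.632\ldots\\
\text{Theorem~\ref{main}}&1.632\ldots&1.632\ldots&1.632\ldots&1.632\ldots\\ \hline
\end{array}
\]
The result concerns large characteristic: with our constant $5$, it is new only for $p$ beyond about $4\cdot10^8$. It says nothing about Ihara's constant $A(q)$, for which $q$ is fixed and $g$ grows.

\medskip

Section~\ref{s1} collects some intersection numbers on $X\times X$. Section~\ref{s2} is where square and non-square fields part ways. We consider a curve $C\subset X\times X$ with many branches highly tangent to the diagonal at a generic point. Intersecting $C$ with $C\circ C$ shows that these branches nearly form a group, and this group is a $p$-group (Proposition~\ref{dichotomy}). The curves which could obstruct our argument have about $\sqrt q$ branches, so they are ruled out when $\sqrt q$ is far from every power of $p$.

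In Section~\ref{s3} we thicken four curves in $X\times X\times X$: the small diagonal, and the three curves obtained from it by applying Frobenius to one coordinate. Every rational point of $X$ lowers the Euler characteristic of their union, while Section~\ref{s2} bounds this Euler characteristic from below. The same computation on $X\times X$ essentially gives~\eqref{Ihara}. The additional factor raises the coefficient of $g\sqrt q$ from $\sqrt2$ to $\sqrt{8/3}$, but it reduces the secondary term, which in~\eqref{Ihara} has size $q^{3/2}$.

The idea of gaining room with an additional variable was suggested by Cochrane's work on Paley graphs \cite{Cochrane}, where two Taylor expansions are multiplied in Stepanov's method. A gain over spectral bounds away from the even powers of $p$ also occurs in the incidence theorems of Lewko \cite{Lewko} and Yu \cite{Yu}. We use no result of these papers. Bounding a Seshadri constant through curves that move is an idea of Ein and Lazarsfeld \cite{EL}, and the passage from a near-group to a group adapts a classical argument that goes back to Fournier \cite{Fournier}. Section~\ref{s4} lists some questions.

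\section{Correspondences in the euclidean space}\label{s1}

We assume $g\ge2$ until Theorem~\ref{main}. Let $k=\overline{\FF}_q$, let $\Omega$ be an algebraic closure of $k(X)$, and let $Y=X_\Omega\times X_\Omega$. We write $F$ for the $q$-Frobenius morphism of $X$ and for its base changes, $\Delta$ for the diagonal, $\Gamma=\{(x,Fx)\}$ and $\Gamma^t=\{(Fx,x)\}$. The fibres of the two projections are $H=X\times\{*\}$ and $V=\{*\}\times X$. For a divisor $B$ on $Y$, we put
\[
b_1=B\cdot V,\qquad b_2=B\cdot H,\qquad \deg B=b_1+b_2,\qquad
\scal{B}{B'}=b_1b'_2+b_2b'_1-B\cdot B'.
\]
This is the scalar product of \cite{HP14}. It is positive semi-definite by the Hodge index Theorem, and $\|\Delta\|^2=2g$.

A \emph{correspondence} is an effective divisor $B$ on $Y$ no component of which is a fibre. For a point $w$ of $X$ with values in an algebraically closed extension of $\Omega$, we denote by $B(w)$ the divisor of degree $b_1$ that $B$ cuts on $\{w\}\times X$. The composite $B\circ B=\pr_{13*}(\pr_{12}^*B\cdot\pr_{23}^*B)$ is a correspondence with partial degrees $b_1^2$ and $b_2^2$, and $(B\circ B)(w)=\sum_{w'\in B(w)}B(w')$, see \cite[Chapter 16]{Fulton}.

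\begin{lem}\label{moving}
Let $C$ be an irreducible correspondence of degree $d$ which is not defined over $k$. Then
\[
0\le C^2\le d^2/2,\qquad C\cdot(C\circ C)\le d^3/2,\qquad C\cdot\Delta\le d^2.
\]
\end{lem}

\begin{preuve}
Some $k$-automorphism of $\Omega$ carries $C$ to another curve $C'$. As the N\'eron--Severi group does not change from $k$ to $\Omega$, the two curves are numerically equivalent, and $C^2=C\cdot C'\ge0$. With $b_1,b_2$ the partial degrees of $C$, both $C^2$ and $\|C\|^2$ are therefore at most $2b_1b_2\le d^2/2$.

Thus $C$ is nef. So is $C\circ C$, because $(C\circ C)\cdot Z=\pr_{12}^*C\cdot\pr_{23}^*C\cdot\pr_{13}^*Z\ge0$ for every curve $Z$. Hence $\|C\circ C\|^2\le2b_1^2b_2^2$, and the Cauchy--Schwarz inequality gives
\[
C\cdot(C\circ C)\le b_1b_2\,d+2(b_1b_2)^{3/2}\le d^3/2 .
\]

Finally, a divisor $B$ induces an endomorphism $\beta$ of the Jacobian, and $\|B\|^2$ is the trace of $\beta\beta^\dagger$ on the Tate module, where $\dagger$ is the Rosati involution \cite{Weil}. For $B=\Delta+2C$ the degree of $\beta$ is odd. The $2g$ eigenvalues of $\beta\beta^\dagger$ are then positive real numbers \cite[\S21]{Mumford} whose product is an integer, so that $\|\Delta+2C\|^2\ge2g=\|\Delta\|^2$. This means $-\scal C\Delta\le\|C\|^2$. Since $d\ge2$, we get $C\cdot\Delta=d-\scal C\Delta\le d+d^2/2\le d^2$.
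\end{preuve}

We shall need an ample class which has large degree on $\Delta$ but remains small on $\Gamma$.

\begin{lem}\label{D}
Let $a>0$ be rational, let $\lambda=q/(N+2g-2)$, and put
\[
D=a(H+V)+\lambda\bigl(\Gamma+(2g-2)H\bigr).
\]
Then $D$ is ample, $D\cdot C\ge a\deg C$ for every curve $C\subset Y$, and
\[
D\cdot\Delta=2a+q,\qquad D\cdot\Gamma=a(q+1),\qquad
D\cdot\Gamma^t\le a(q+1)+\lambda(q^2+2gq+2g-1).
\]
\end{lem}

\begin{preuve}
Let $T=\Gamma+(2g-2)H$. From $\Gamma^2=q(2-2g)$ and $\Gamma\cdot H=q$ we get $T\cdot\Gamma=0$ and $T\cdot H>0$, so $T$ is nef. Moreover $T\cdot\Delta=N+2g-2$ and $T\cdot\Gamma^t=\sharp X(\FF_{q^2})+2g-2$, to which we apply Weil's bound.
\end{preuve}

\section{Contact with the diagonal at a generic point}\label{s2}

In this Section we fix a point $x\in X(\Omega)\setminus X(k)$, and we bound the contact that a curve can have with $\Delta$ at $(x,x)$. The result needed later is Corollary~\ref{order}. Note that an irreducible curve $C\ne\Delta$ through $(x,x)$ is not defined over $k$, for otherwise $C\cap\Delta$ would consist of $k$-points.

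\subsection{The roots of a correspondence}

Choose a local parameter $z$ of $X_\Omega$ at $x$. It gives local coordinates $z_1,z_2$ on $Y$ at $(x,x)$, and we put $t=z_1$ and $u=z_2-z_1$. Let $L$ be an algebraic closure of $\Omega((t))$, with the valuation $v$ such that $v(t)=1$. The function $z$ identifies the points of $X(L)$ that specialize to $x$ with the elements of $L$ of positive valuation. In particular, $t$ is a geometric generic point of $X_\Omega$.

\begin{defi}
The \emph{roots} of a correspondence $B$ are the points of the divisor $B(t)$ that specialize to $x$, counted with multiplicity.
\end{defi}

These are the roots of the Weierstrass polynomial, in the variable $z_2$, of a local equation of $B$ at $(x,x)$. If $B$ and $B'$ have no common component, their local intersection number is the valuation of the resultant, so that
\begin{equation}\label{resultant}
B\cdot B'\ge(B\cdot B')_{(x,x)}=\sum_{w,w'}v(w-w'),
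\end{equation}
where $w$ and $w'$ run through the roots of $B$ and $B'$. All the terms are positive.

Let $\Gcal$ be the group of the $\Omega$-automorphisms $\sigma$ of $L$ such that $v(\sigma c-c)>v(c)$ for all $c\in L^\times$. Such a $\sigma$ preserves $v$, and it satisfies $\sigma(B(w))=B(\sigma w)$ for every correspondence $B$. If it fixes $t$, then it fixes $\Omega((t))$ by continuity. The stabilizer $\Gcal_t$ therefore has finite orbits on $L$.

\begin{lem}\label{group}
\begin{enumerate}
\item If $w\in L$ and $v(w-t)>1$, then $w=\sigma t$ for some $\sigma\in\Gcal$.
\item The cardinality of a finite orbit in $L$ of a subgroup of $\Gcal$ is a power of $p$.
\end{enumerate}
\end{lem}

\begin{preuve}
The finite extension of $\Omega((t))$ generated by $w$ is also finite over $\Omega((w))$, so $L$ is an algebraic closure of both fields. The isomorphism $\Omega((t))\to\Omega((w))$ sending $t$ to $w$ thus extends to an automorphism $\sigma_0$ of $L$, which preserves $v$. The residue of $\sigma_0c/c$ depends only on $v(c)$ modulo $\ZZ$, and defines a character $\QQ/\ZZ\to\Omega^\times$. By the structure of tame inertia, the same character comes from an automorphism $\tau$ of $L$ over $\Omega((t))$. Then $\sigma=\sigma_0\tau^{-1}$ proves item 1.

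Let $\sigma\in\Gcal$ and $w\in L$, with $c=\sigma w-w\neq0$. Then $\sigma^mw-w=\sum_{j<m}\sigma^jc$ differs from $mc$ by an element of valuation greater than $v(c)$, so it is nonzero when $p\nmid m$. Hence the permutation group induced on a finite orbit has no nontrivial element of order prime to $p$. It is a $p$-group, and item 2 follows.
\end{preuve}

\subsection{High contact forces a $p$-group}

Let $C\ne\Delta$ be an irreducible correspondence of degree $d$ through $(x,x)$. For a real number $\kappa>0$, let $\nu(\kappa)$ be the number of its roots $w$ such that $v(w-t)\ge\kappa$.

\begin{prop}\label{dichotomy}
Suppose that $\nu=\nu(\kappa)$ satisfies $\nu^3\kappa>27d^3$. Then:
\begin{enumerate}
\item there is a power $P\ge p$ of $p$ such that $\frac45\nu\le P\le\frac54\nu$;
\item $\nu^2\kappa\le9gd$.
\end{enumerate}
\end{prop}

\begin{preuve}
Since $\nu\le d$, we have $\kappa>27$. All the points of $C(t)$ have the same multiplicity $\mu$, which is the inseparable degree of the first projection of $C$, hence a power of $p$. Let $\Sigma$ be the set of the distinct roots $w$ of $C$ with $v(w-t)\ge\kappa$, and let $n=\sharp\Sigma$, so that $\nu=\mu n$. For $\sigma\in\Gcal$, put
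\[
\ell(\sigma)=\sharp(\sigma\Sigma\setminus\Sigma).
\]
Then $\ell(\sigma\sigma')\le\ell(\sigma)+\ell(\sigma')$ and $\ell(\sigma^{-1})=\ell(\sigma)$, and $\ell$ vanishes on $\Gcal_t$. By Lemma~\ref{group}, we may choose for each $w\in\Sigma$ an element $\sigma_w\in\Gcal$ with $\sigma_wt=w$.

\medskip
\emph{The roots are nearly closed under composition.} For $w,w'\in\Sigma$, the point $\sigma_ww'$ belongs to $C(w)$ with multiplicity $\mu$, and
\[
v(\sigma_ww'-t)\ge\min\bigl(v(w'-t),v(w-t)\bigr)\ge\kappa .
\]
Thus each pair $(w,w')$ contributes $\mu^2$ times the point $\sigma_ww'$ to $(C\circ C)(t)$, and this point is a root of $C$ only if it lies in $\Sigma$. Write $C\circ C=mC+B$, where $C$ is not a component of $B$. Then $B$ has at least $\mu^2\sum_{w\in\Sigma}\ell(\sigma_w)$ roots $w''$ with $v(w''-t)\ge\kappa$. By~\eqref{resultant} and Lemma~\ref{moving},
\[
\nu\kappa\,\mu^2\sum_{w\in\Sigma}\ell(\sigma_w)\le B\cdot C\le(C\circ C)\cdot C\le\frac{d^3}2<\frac{\nu^3\kappa}{54}.
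\]
Hence $\sum_w\ell(\sigma_w)<n^2/54$, and the set $A=\{w\in\Sigma\mid\ell(\sigma_w)\le n/10\}$ satisfies $\sharp(\Sigma\setminus A)<5n/27$.

\medskip
\emph{They are close to an orbit.} Suppose that $\ell(\sigma)\le2n/5$. Then $\sharp(\sigma A\cap A)>3n/5-10n/27>0$, so $\sigma w=w'$ for some $w,w'\in A$, that is
\begin{equation}\label{doublecoset}
\sigma\in\sigma_{w'}\,\Gcal_t\,\sigma_w^{-1}.
\end{equation}
In particular $\ell(\sigma)\le n/5$. It follows that $\Kcal=\{\sigma\in\Gcal\mid\ell(\sigma)\le n/5\}$ is a subgroup. Its orbit $R=\Kcal t$ contains $A$, so $\sharp R>4n/5$. This orbit is finite by~\eqref{doublecoset}, since $\Gcal_t$ has finite orbits.

Let $S=\Sigma\cap R$ and $s=\sharp S$, so that $4n/5<s\le n$. For $\sigma\in\Kcal$ we have $\sharp(\sigma S\cap S)\ge s-n/5$. Averaging over the finite transitive group that $\Kcal$ induces on $R$, we get $s^2/\sharp R\ge s-n/5$. As $(4s-n)(s-n)\le0$, this gives $\sharp R\le5n/4$.

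By Lemma~\ref{group}, $\sharp R$ is a power of $p$. It is not $1$, for otherwise $A=\{t\}$, and $t$ is not a root of $C\neq\Delta$. Thus $P=\mu\,\sharp R$ proves item 1. In particular $\nu\ge2$.

\medskip
\emph{The genus.} Blow up $(x,x)$, then the point where the strict transform of $\Delta$ meets the exceptional curve, and so on. After $j$ steps, in the coordinates $(t,u/t^j)$, the strict transform of $C$ has multiplicity
\[
\sum_{v(w-t)>j}\min\bigl(1,v(w-t)-j\bigr)
\]
at the origin, the sum being over the roots of $C$. This is at least $\nu$ for $0\le j<\lfloor\kappa\rfloor$. The canonical class of $Y$ is numerically $(2g-2)(H+V)$, so adjunction and Lemma~\ref{moving} give
\[
\frac{\nu^2\kappa}4\le\lfloor\kappa\rfloor\,\nu(\nu-1)\le2p_a(C)=2+C^2+(2g-2)d\le\frac{d^2}2+2gd .
\]
Now $d^2<\nu^2(\kappa/27)^{2/3}\le\nu^2\kappa/27$. Hence $(\frac14-\frac1{54})\nu^2\kappa\le2gd$, which implies item 2.
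\end{preuve}

\subsection{The case where $q$ is not a square}

For an ideal $\bb\subset\Ocal_Y$ of finite colength and an irreducible curve $C$, let $\ord_C(\bb)$ be the degree of the divisor that $\bb$ defines on the normalization of $C$. Fix an integer $J$ with $1\le J\le q$, and put
\begin{equation}\label{theta}
\theta=\frac92\,J^{1/3}q^{2/3}+\frac{45}2\,\frac{Jg}{\sqrt{pq}}+\varepsilon\Bigl(\frac54\,\frac{Jq^{3/2}}{\sqrt p}\Bigr)^{1/2},
\end{equation}
where $\varepsilon=0$ if $q=p$ and $\varepsilon=1$ otherwise.

\begin{cor}\label{order}
Suppose that $q$ is not a square. Let $\bb$ be the ideal supported at $(x,x)$ and generated there by $u^J$ and $t^q$. Then $\ord_C(\bb)\le\theta\deg C$ for every irreducible curve $C\ne\Delta$ of $Y$.
\end{cor}

\begin{preuve}
If $C$ is a fibre, then $\ord_C(\bb)\le J\le\theta$. So let $C$ be a correspondence of degree $d$ through $(x,x)$. A branch of $C$ on which $t$ has order $e$ accounts for $e$ roots $w$, and $u$ has order $e\,v(w-t)$ on it. Therefore
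\[
\ord_C(\bb)=\sum_w\min\bigl(J\,v(w-t),\,q\bigr)=J\int_0^{q/J}\nu(\kappa)\,d\kappa .
\]
We split the range of integration into three parts, which account for the three terms of~\eqref{theta}.

On the first part, $\nu(\kappa)\le3d\kappa^{-1/3}$. It contributes at most $\frac92J^{1/3}q^{2/3}d$. Elsewhere, Proposition~\ref{dichotomy} applies.

The second part consists of the remaining $\kappa$ such that $\nu(\kappa)\ge\nu_0=\frac45\sqrt{pq}$. There we have $\nu(\kappa)\le3\sqrt{gd/\kappa}$, hence also $\kappa\le9gd/\nu_0^2$. This part contributes at most $18Jgd/\nu_0=\frac{45}2Jgd/\sqrt{pq}$.

On the third part, the power $P$ of Proposition~\ref{dichotomy} is less than $\sqrt{pq}$. As $q$ is not a square, $p\le P\le\sqrt{q/p}$. So this part is empty if $q=p$. In general $\nu(\kappa)\le\frac54\sqrt{q/p}$ on it, and its contribution is at most $\frac54q^{3/2}/\sqrt p$. By~\eqref{resultant} and Lemma~\ref{moving}, the contribution is also at most $J\,(C\cdot\Delta)\le Jd^2$. We bound it by the geometric mean of these two numbers.
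\end{preuve}

\begin{rk}
Suppose that $q$ is a square and that $X$ is the Hermitian curve. The plane projection from $Fx$ has degree $\sqrt q$ and is totally ramified at $x$. The pairs of distinct points having the same image form a correspondence with $\sqrt q-1$ roots, all satisfying $v(w-t)=q/(\sqrt q-1)$. This is the case $P=\sqrt q$, which the Corollary excludes.
\end{rk}

\section{Bounds from the threefold}\label{s3}

We now work on $W=X\times X\times X$ over $k$, with coordinates $(x_1,x_2,x_3)$. We keep the integer $J$ and the $\QQ$-divisor $D$ of Lemma~\ref{D}, which is defined over $k$. For $n$ sufficiently divisible, we put $\Lcal_n=\pr_{12}^*\Ocal(nD)$.

\subsection{Four thick curves}

Consider the four copies of $X$
\[
\Lambda_0=\{(x,x,x)\},\quad \Lambda_1=\{(Fx,x,x)\},\quad \Lambda_2=\{(x,Fx,x)\},\quad \Lambda_3=\{(x,x,Fx)\}.
\]
For $i=1,2,3$, the curve $\Lambda_i$ is the transversal intersection of the smooth surfaces $U_i$ and $G_i$ defined by
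\[
\begin{array}{lll}
U_1:x_2=x_3,\qquad&U_2:x_1=x_3,\qquad&U_3:x_1=x_2,\\
G_1:x_1=Fx_3,&G_2:x_2=Fx_3,&G_3:x_3=Fx_1.
\end{array}
\]
These surfaces are pull-backs of the diagonal, whence $U_i\cdot\Lambda_i=2-2g$ and $G_i\cdot\Lambda_i=q(2-2g)$. The degree of $\Lcal_n$ on $\Lambda_i$ is $nd_i$, where
\[
d_0=d_3=D\cdot\Delta,\qquad d_1=D\cdot\Gamma^t,\qquad d_2=D\cdot\Gamma .
\]

\begin{defi}
Let $\bb_0$ be the $J$-th power of the ideal of $\Lambda_0$. For $i=1,2,3$, let $\bb_i=\Ocal_W(-JU_i)+\Ocal_W(-G_i)$. We put
\[
\Fcal_n=\Lcal_n\otimes\Ocal_W/(\bb_0^n\cap\bb_1^n\cap\bb_2^n\cap\bb_3^n).
\]
\end{defi}

\begin{quote}
{\em{\bfseries Strategy.~---} We estimate $\chi(\Fcal_n)$ twice as $n\to\infty$. From above, we use that the four curves meet at each rational point. From below, we project onto the third factor and use Corollary~\ref{order} on the generic fibre.}
\end{quote}

\begin{lem}\label{upper}
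We have
\[
\limsup_{n\to\infty}\frac{\chi(\Fcal_n)}{J^2n^3}\le
(2g-2)\Bigl(\frac J3+\frac q{2J}+\frac12\Bigr)+\frac{d_0}2+\frac{d_1+d_2+d_3}{2J}-N .
\]
\end{lem}

\begin{preuve}
The conormal bundle of $\Lambda_0$ is the sum of two copies of the canonical bundle of $X$. By Riemann--Roch,
\begin{align*}
\chi(\Lcal_n/\bb_0^n\Lcal_n)&=\sum_{0\le m<nJ}(m+1)\bigl(nd_0+m(2g-2)+1-g\bigr)\\
&=\Bigl(\frac{d_0}2+(2g-2)\frac J3\Bigr)J^2n^3+O(n^2).
\end{align*}
For $i\ge1$, the sheaf $\Ocal_W/\bb_i^n$ has a filtration whose quotients are the $\Ocal_{\Lambda_i}(-jU_i-lG_i)$, for $0\le l<n$ and $0\le j<J(n-l)$. Summing over these pairs,
\begin{align*}
\chi(\Lcal_n/\bb_i^n\Lcal_n)&=\sum_{j,l}\bigl(nd_i+(j+ql)(2g-2)+1-g\bigr)\\
&=\Bigl(\frac{d_i}{2J}+(2g-2)\Bigl(\frac16+\frac q{6J}\Bigr)\Bigr)J^2n^3+O(n^2).
\end{align*}
The sheaf $\Ocal_W/\bigcap_i\bb_i^n$ injects into $\bigoplus_{i=0}^3\Ocal_W/\bb_i^n$, with a cokernel of finite length. The map $(f_0,f_1,f_2,f_3)\mapsto(f_i-f_0)_{1\le i\le3}$ sends this cokernel onto $\bigoplus_{i=1}^3\Ocal_W/(\bb_0^n+\bb_i^n)$. So it suffices to prove that each of these three sheaves has length $J^2n^3/3+O(n^2)$ at $(s,s,s)$, for every $s\in X(\FF_q)$.

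Take $i=3$, the other two cases being the same up to a permutation of the factors. Let $\zeta\in\FF_q(X)$ be a local parameter at $s$, and let $\zeta_1,\zeta_2,\zeta_3$ be its pull-backs to $W$. The functions
\[
\alpha=\zeta_1-\zeta_2,\qquad\beta=\zeta_3-\zeta_1,\qquad\gamma=\zeta_3-\zeta_1^q
\]
form a system of local coordinates at $(s,s,s)$, in which $\bb_0=(\alpha,\beta)^J$ and $\bb_3=(\alpha^J,\gamma)$. The length is the number of monomials $\alpha^j\beta^m\gamma^l$ with $j+m<nJ$ and $j<J(n-l)$, namely
\[
\sum_{0\le l<n}\ \sum_{0\le j<J(n-l)}(nJ-j)=\Bigl(\frac12-\frac16\Bigr)J^2n^3+O(n^2).
\]
\end{preuve}

\begin{lem}\label{lower}
Suppose that $q$ is not a square and that $a>3J+\theta$. Then $\chi(\Fcal_n)\ge-O(n^2)$.
\end{lem}

\begin{preuve}
Let $y\in X(\Omega)$ be the generic point of $X$, and let $x\in X(\Omega)$ be the point such that $Fx=y$. The fibre of $\pr_3$ over $y$ is $Y$. On it, the ideals $\bb_0,\bb_1,\bb_2,\bb_3$ are supported at the four distinct points
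\[
(y,y),\qquad(Fy,y),\qquad(y,Fy),\qquad(x,x).
\]
Let $\bb\subset\Ocal_Y$ be their product. Each of the first three contains the $J$-th power of the maximal ideal. Its order on an irreducible curve $C$ is thus at most $J$ times the multiplicity of $C$ at the point, hence at most $J\deg C$. Since $G_3$ cuts $q$ times the fibre $\{x\}\times X$ on $Y$, the fourth ideal is $(u^J,t^q)$. Corollary~\ref{order} gives
\[
\ord_C(\bb)\le(3J+\theta)\deg C\quad\text{for }C\neq\Delta,\qquad\text{while}\qquad\ord_\Delta(\bb)=J+q .
\]
By Lemma~\ref{D}, there is a rational $\eta>0$ such that $D\cdot C\ge(1+\eta)\ord_C(\bb)$ for all irreducible curves $C$.

Let $\pi$ be the blow-up of $\bb$, and let $E$ be its exceptional divisor. The class $-E$ is relatively ample, and $E$ has degree $\ord_C(\bb)$ on the strict transform of $C$. So $\pi^*D-(1+\eta)E$ is nef. As $\pi^*D-\delta E$ is ample for small $\delta>0$, the class $\pi^*D-E$ is ample. For $n$ large we have $\pi_*\Ocal(-nE)=\bb^n$ and the higher direct images vanish \cite[Lemma 5.4.24]{Laz}, so Serre vanishing gives $H^1(Y,\bb^n\otimes\Ocal(nD))=0$. The restriction map
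\[
H^0(Y,\Ocal(nD))\longrightarrow H^0(Y,\Ocal(nD)\otimes\Ocal_Y/\bb^n)
\]
is therefore onto.

The support of $\Fcal_n$ is finite over the third factor. The target of this map is the geometric generic fibre of the coherent sheaf $\pr_{3*}\Fcal_n$, whose rank $r$ is thus $O(n^2)$. Its source is spanned by sections of $\Ocal(nD)$ defined over $k$, and these give global sections of $\pr_{3*}\Fcal_n$. Hence $\pr_{3*}\Fcal_n$ contains $\Ocal_X^{\,r}$ with a torsion quotient, and $\chi(\Fcal_n)\ge r(1-g)$.
\end{preuve}

Combining Lemmas~\ref{D}, \ref{upper} and~\ref{lower}, and letting $a$ decrease to $3J+\theta$, we obtain the following.

\begin{prop}\label{general}
If $q$ is not a square and $g\ge2$, then for every integer $1\le J\le q$,
\begin{multline*}
N\le(2g-2)\Bigl(\frac J3+\frac q{2J}+\frac12\Bigr)+(3J+\theta)\,\frac{q+J+2}J\\
+\frac q2+\frac q{2J}+\frac{q\,(q^2+2gq+2g-1)}{2J\,(N+2g-2)},
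\end{multline*}
where $\theta$ is given by~\eqref{theta}.
\end{prop}

\subsection{The bound over non-square fields}

It remains to choose $J$. The quantity $J/3+q/(2J)$ is smallest at $J=\sqrt{3q/2}$.

\begin{theo}\label{main}
Let $q$ be an odd power of a prime $p$. Every absolutely irreducible smooth projective curve $X$ of genus $g$ over $\FF_q$ satisfies
\[
\sharp X(\FF_q)\le\sqrt{8/3}\;g\sqrt q+5\,q^{3/2}p^{-1/6}.
\]
In particular, $\sharp X(\FF_p)\le\sqrt{8/3}\;g\sqrt p+5p^{4/3}$ for every curve over a prime field.
\end{theo}

\begin{preuve}
Put $M=q^{3/2}p^{-1/6}$, so that $M\ge q^{4/3}\ge p^{1/3}q$. The claim follows from Weil's bound if $g\le1$, and from~\eqref{Ihara} if $g\ge3q/2$. For $g<3q/2$, Weil's bound gives
\[
N-\sqrt{8/3}\;g\sqrt q\le0.551\,q^{3/2}+q+1\le\bigl(0.551\,p^{1/6}+1.5\,p^{-1/3}\bigr)M,
\]
which is less than $5M$ when $p\le8^6$. We may thus assume that $2\le g<3q/2$, that $p>8^6$, and that $N>5M$. Then $q<M/64$ and $q^{7/6}<M/8$.

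We apply Proposition~\ref{general} with $J=\lceil\sqrt{3q/2}\,\rceil$. The first term is at most
\[
2g\Bigl(\sqrt{2q/3}+\frac56\Bigr)\le\sqrt{8/3}\;g\sqrt q+\frac52\,q .
\]
For the second one, \eqref{theta} and $J\ge\sqrt{3q/2}$ give
\[
(3J+\theta)\,\frac qJ\le3q+3.94\,q^{4/3}+\frac{135}4\,\frac{q^{3/2}}{p^{1/2}}+1.02\,\varepsilon\,\frac{q^{3/2}}{p^{1/4}} .
\]
Here $3q<0.05M$, and the third summand is less than $0.53M$. The second and the fourth add up to at most $3.94M$. Indeed, either $q=p$ and $\varepsilon=0$, or $q\ge p^3$, in which case $q^{4/3}<M/64$ and $q^{3/2}p^{-1/4}<M/2$. Since $(J+2)/q<0.003$, the second term of Proposition~\ref{general} is less than $4.54M$.

Next, $q/2+q/(2J)\le q$. Finally $q^2+2gq+2g-1\le5q^2$ and $N>5q^{4/3}$, so the last term is at most $q^{7/6}/2<M/16$. Altogether,
\[
N-\sqrt{8/3}\;g\sqrt q\le\Bigl(4.54+\frac{3.5}{64}+\frac1{16}\Bigr)M<5M .
\]
\end{preuve}

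As usual, let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\FF_q$.

\begin{cor}
Let $q$ run through non-square prime powers whose characteristic $p$ tends to infinity, and let $g$ vary with $q$ so that $g\,p^{1/6}/q\to\infty$. Then
\[
\limsup\frac{N_q(g)}{g\sqrt q}\le\sqrt{8/3}.
\]
In particular $N_q(\lfloor g_2\rfloor)\le\bigl(\sqrt{2/3}+o(1)\bigr)q^{3/2}$, whereas $N_q(g_2)=q^{3/2}+1$ when $q$ is a square.
\end{cor}

\section{Questions}\label{s4}

The method leaves the following points open.

\begin{enumerate}
\item Can Weil's bound over $\FF_p$ be lowered by a constant factor as soon as $g\ge p^{1/2+\eta}$? Products of more copies of $X$ leave more room on the generic fibre, but we lack an analogue of Corollary~\ref{order} for them.
\item The exponent $5/6$ comes from the triple intersection in Proposition~\ref{dichotomy}. The maximal curves of Giulietti and Korchm\'aros \cite{GK}, which are not covered by the Hermitian curve, have genus about $q^{5/6}/2$. Are the two facts related?
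\item We have no reason to think that $\sqrt{8/3}$ is optimal. Is $N_p(g)=o(g\sqrt p)$ when $g$ is proportional to $p$?
\item Can the bounds of order $n\ge2$ of \cite{HP14} be lowered by a constant factor when $g/q$ is large? The end point of this question is whether $A(q)<\sqrt q-1$ for some non-square $q$.
\end{enumerate}

\end{document}
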